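# The generic basis theorem for finite-dimensional Jacobian algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cerulli Irelli, Labardini-Fragoso and Schröer conjectured that the generic Caldero–Chapoton functions form a basis of the algebra spanned by all Caldero–Chapoton functions. We prove this, with principal coefficients and over the integers, for every finite-dimensional Jacobian algebra. After any specialization of the coefficients, the generic functions that remain nonzero form a basis. We assume no reddening sequence, no rank condition and no non-degeneracy. The main ingredient is a saturation theorem for general presentations, which also gives the reciprocity of generic tropical $F$-polynomials. The conjecture is false for infinite-dimensional Jacobian algebras.

## 1. Introduction

We work over $\mathbb C$. Let $Q$ be a finite quiver with vertices $1,\dots,n$, and let $W$ be a possibly infinite linear combination of cycles of length at least $2$. Loops and $2$-cycles are allowed. Let $\Lambda$ be the completed Jacobian algebra, with arrow ideal $\mathfrak m$, simple modules $S_i$ and indecomposable projectives $P_i$.

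Projectives are finite direct sums of the $P_i$. Other modules are finite-dimensional, except possibly for cokernels of maps between projectives and their submodules. A *weight* $m$ is a linear form $m(E)=\sum m_i\dim E_i$. The standard basis of $\mathbb Z^n$ is $\varepsilon_1,\dots,\varepsilon_n$. Put
$$[A,E]=\hom(A,E)-\operatorname{ext}^1(A,E),\qquad \langle A,E\rangle=[A,E]-[E,A].$$
The second expression is a bilinear form in the dimension vectors (§2.2). We write $\beta d=\langle d,-\rangle$. Up to sign, $\beta$ is the exchange matrix of $Q$.

A *presentation* is a map of projectives $X=(X_1\to X_0)$. Its weight is $m=\hom(X_0,-)-\hom(X_1,-)$. If $M=\operatorname{coker}X$ is finite-dimensional, put
$$C(X)=\sum_{e\in\mathbb N^n}\chi(\operatorname{Quot}_eM)\,x^{\beta e-m}y^e,$$
where $\operatorname{Quot}_eM$ is the variety of quotients of dimension vector $e$. At $y=1$ these are the Caldero–Chapoton functions of [CLS] for $\Lambda^{\rm op}$; the summands $P_i\to0$ are the decorations. Since $C(X\oplus X')=C(X)C(X')$, these functions span a $\mathbb Z[y^{\pm1}]$-algebra $\mathcal A$, the *Caldero–Chapoton algebra*.

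Suppose $\dim\Lambda<\infty$. Let $C_m$ and $d(m)$ be the values of $C(X)$ and $\underline\dim M$ on a general presentation of weight $m\in\mathbb Z^n$. By Plamondon [P], the $C_m$ are exactly the generic functions of the strongly reduced components. Conjecture 1.1 of [CLS] says that the generic functions form a basis of the Caldero–Chapoton algebra at $y=1$.

### Previous results

- Geiss, Leclerc and Schröer [GLS] proved the basis property for unipotent cells, including acyclic quivers.
- Linear independence is known when $\ker\beta\cap\mathbb N^n=0$ [P, CLS, GLFS].
- Qin [Q] proved that the generic functions form a basis of the upper cluster algebra when the potential is non-degenerate, the extended exchange matrix has full rank, and the seed is injective-reachable (there is a reddening sequence).
- The rank condition was removed for surfaces with at least two boundary marked points in [GLFS]. Fei [F2], using [CMMM], removed it in general, obtaining a basis of the middle cluster algebra. He still assumes reachability.

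These spanning theorems all concern quivers with a reddening sequence. They do not apply, for example, to once-punctured closed surfaces, which have finite-dimensional Jacobian algebras [L].

### New results

**Theorem A.** *Let $\Lambda$ be any finite-dimensional Jacobian algebra.*

1. *For every presentation $X$ of weight $m$ with cokernel $M$,*
$$C(X)=\sum_{\substack{e\in\mathbb N^n\\ e+d(m-\beta e)\le\underline\dim M}}c_e\,y^eC_{m-\beta e}\qquad\text{with }c_e\in\mathbb Z.$$
*The $C_m$, $m\in\mathbb Z^n$, form a $\mathbb Z[y^{\pm1}]$-basis of $\mathcal A$.*
2. *Specialize the $y_i$ to nonzero elements of a field. The $C_m$ that do not become zero form a basis of the span of all specialized functions $C(X)$. If $C_{\varepsilon_1},\dots,C_{\varepsilon_n}$ do not become zero, then no $C_m$ does.*

Taking $y=1$ proves the conjecture for all finite-dimensional Jacobian algebras, provided that the zero function is discarded if it occurs. I do not know whether it ever occurs at $y=1$. It does not if $\ker\beta\cap\mathbb N^n=0$, or if all $\chi(\operatorname{Quot}_eP_i)$ are nonnegative. I do not claim that $\mathcal A$ equals the upper cluster algebra.

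For a module $N$, let $\hom(m,N)$ be the generic value of $\hom(\operatorname{coker}X,N)$ in weight $m$, and put
$$f_N(m)=\max_{U\subseteq N}m(U).$$
Let $\operatorname{Sub}N$ be the class of submodules of powers of $N$. Call $N$ *$\tau^-$-rigid* if $\operatorname{Ext}^1(\operatorname{Sub}N,N)=0$. This is $E$-rigidity in the sense of [CLS].

**Theorem B (saturation).** *Let $N$ be a $\tau^-$-rigid module over any Jacobian algebra. Then $\hom(m,N)=f_N(m)$ for all $m\in\mathbb Z^n$.*

Fei [F1] proved this for modules reachable by mutation.

**Corollary C.** *Suppose $\dim\Lambda<\infty$. Let $M_m$ be the cokernel of a general presentation of weight $m$, and $N_\theta$ the kernel of a general injective copresentation of weight $\theta$.*

1. *The convex hull of the dimension vectors of the quotients of $M_{km}$ is $k$ times that of $M_m$, for all $k\ge1$.*
2. $\displaystyle\max_{M_m\twoheadrightarrow A}\theta(A)=\max_{U\subseteq N_\theta}m(U)$.

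Part 2 is the symmetry of the Fock–Goncharov duality pairing for generic functions. Fei [F1] proved it for mutation-acyclic quivers, and when one of the weights is reachable.

**Theorem D.** *Conjecture 1.1 of [CLS] fails for an infinite-dimensional Jacobian algebra whose quiver is $2$-acyclic and has invertible exchange matrix.*

Sections 3 and 4 prove Theorem B. Sections 5 and 6 deduce Theorem A, and Section 7 gives the counterexample. No mutations are used.

## 2. Preliminaries

Until the proof of Corollary C, $\Lambda$ may be infinite-dimensional. Each invariant of a presentation that we use depends only on its reduction modulo some $\mathfrak m^p$, and "general" refers to that reduction. We write $D=\operatorname{Hom}_{\mathbb C}(-,\mathbb C)$, and $Y^*=\operatorname{Hom}_\Lambda(Y,\Lambda)$ for projective $Y$.

For a bounded complex $Y$ of projectives put $H^j(Y,E)=H^j\operatorname{Hom}(Y,E)$. The weight of $Y$ is $E\mapsto\sum(-1)^j\dim H^j(Y,E)$.

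### 2.1. General presentations

We use two results valid over any finite-dimensional algebra.

- A general map $X_1\to X_0$ is homotopy equivalent to a general map between projectives without common summands [DF]. So generic values depend only on the weight, and $\hom(m,N)$ is subadditive in $m$.
- We have $\hom(m,N)\ge f_N(m)$, and by [F1, Theorem 3.6],
$$\hom(km,N)=kf_N(m)\quad\text{for all sufficiently divisible }k\ge1.\tag{2.1}$$

Call $m$ a *hole* of $N$ if $\hom(m,N)>f_N(m)$.

Consider a family of modules of dimension vector $d$ over a smooth irreducible variety. Let $Z$ be the closure of the union of their orbits in the representation space. If $\kappa$ is the Kodaira–Spencer map to $\operatorname{Ext}^1(E,E)$ at a member $E$, then
$$\dim Z-\dim GL_d\ \ge\ \operatorname{rank}\kappa-\hom(E,E).\tag{2.2}$$

### 2.2. Three-term complexes

For a module $A$, the arrows and the second cyclic derivatives of $W$ define the standard complex
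$$R(A):\quad\bigoplus_iP_i\otimes A_i\to\bigoplus_{a:i\to j}P_i\otimes A_j\to\bigoplus_{a:i\to j}P_j\otimes A_i\to\bigoplus_iP_i\otimes A_i$$
in degrees $3,2,1,0$. It has $H_0=A$ and $H_1=0$. The complex $R(A)^*$, read backwards, is $R(DA)$ (see [Gi, BIRS]). Hence the groups $H^j(R(A),E)$ for $j=0,1,2,3$ are
$$\operatorname{Hom}(A,E),\quad\operatorname{Ext}^1(A,E),\quad D\operatorname{Ext}^1(E,A),\quad D\operatorname{Hom}(E,A).\tag{2.3}$$
In particular $\langle-,-\rangle$ is bilinear, and $R(A)$ has weight $\beta\,\underline\dim A$.

For a complex of projectives $Y=(Y_2\xrightarrow uY_1\xrightarrow vY_0)$, put $K(Y)=\operatorname{coker}v$ and $A(Y)=D\operatorname{coker}u^*$. If $A(Y)$ is finite-dimensional, then
$$H^0(Y,E)=\operatorname{Hom}(K(Y),E),\qquad H^2(Y,E)=D\operatorname{Hom}(E,A(Y)).\tag{2.4}$$

**Lemma 2.1.**

(a) *Let $X$ have weight $m$ and cokernel $M$. Let $0\to K\to M\to A\to0$ be exact, with $\dim A<\infty$. There is a three-term complex $Y$ of weight $m-\beta\,\underline\dim A$ with $K(Y)=K$, $A(Y)=A$ and $Y_2=\bigoplus P_i\otimes A_i$.*

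(b) *Let $Y$ be a three-term complex of weight $\mu$ with $A=A(Y)$ finite-dimensional. There is a presentation of weight $\mu+\beta\,\underline\dim A$ whose cokernel $M$ fits into an exact sequence $0\to K(Y)\to M\to A\to0$.*

*Proof.* (a) Lift $M\to A$ to a chain map $X\to R=R(A)$. Its shifted cone is
$$R_3\to X_1\oplus R_2\to X_0\oplus R_1\to R_0.$$
The last map is onto, so it splits off, leaving $Y$. We have $K(Y)=K$ because $H_1R=0$, and $A(Y)=A$ by self-duality.

(b) Since $H_1R(DA)=0$, the identity of $DA$ lifts to a chain map from $Y_0^*\to Y_1^*\to Y_2^*$ to $R(DA)$. Its cone is exact in degrees $0$ and $1$, so it is homotopy equivalent to a two-term complex. Dualizing gives a presentation $X$ and a triangle $Y\to X\to R(A)\to Y[1]$. Now take homology. ∎

### 2.3. Extension closures of bricks

The next lemma is a version of the familiar Ext-quiver construction of Kontsevich and Soibelman.

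**Lemma 2.2.** *Let $T_1,\dots,T_r$ be modules with $\hom(T_a,T_b)=\delta_{ab}$. Their extension closure is equivalent to the module category of a Jacobian algebra, with the $T_a$ corresponding to the simples.*

*Proof.* Choose cocycles $\xi_\alpha$ representing bases of the groups $\operatorname{Ext}^1_{\mathbb CQ}(T_a,T_b)$. They are the arrows of a quiver $Q'$. For a representation $V$ of $Q'$, let $E(V)$ be $\bigoplus T_a\otimes V_a$, with $\sum\xi_\alpha\otimes V_\alpha$ added to the action of the arrows.

This exact functor induces isomorphisms on $\operatorname{Hom}$ and $\operatorname{Ext}^1$ between simples, and both categories are hereditary. By the five lemma it identifies nilpotent representations of $Q'$ with the extension closure of the $T_a$ among representations of $Q$.

Expanding $\operatorname{tr}W(E(V))$ gives a potential $W'$ on $Q'$. Each coefficient is a finite sum, because the $T_a$ are nilpotent. There is no constant or linear term, because the $T_a$ are $\Lambda$-modules.

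The Jacobian relations say that the differential of the trace of the potential vanishes. The differential of $\operatorname{tr}W$ always vanishes along orbits. The tangent space to the orbit of $E(V)$ and the variations of $V$ together span the representation space of $Q$. Indeed, this holds when all $V_\alpha=0$, and it is an open $GL(V)$-invariant condition, so it holds for all nilpotent $V$. Thus $E(V)$ satisfies the relations of $W$ exactly when $V$ satisfies those of $W'$. ∎

## 3. Slope quotients of general presentations

Fix a real weight $\theta$. Choose a weight $\rho$ with positive coordinates that are linearly independent over $\mathbb Q(\theta_1,\dots,\theta_n)$, and put $\theta_s=\theta-s\rho$.

Let $\mathcal F_{>s}$ be the torsion-free class of modules all of whose nonzero submodules have $\theta_s>0$. Define $\mathcal F_{\ge s}$ likewise. The semistable modules
$$\mathcal S_s=\{E\in\mathcal F_{\ge s}:\theta_s(E)=0\}$$
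form an abelian subcategory closed under extensions, and $\operatorname{Hom}(\mathcal S_s,\mathcal F_{>s})=0$. For $s>0$, the choice of $\rho$ makes all dimension vectors in $\mathcal S_s$ proportional.

**Throughout this section we assume that some $\mathfrak m^p$, $p\ge1$, annihilates $\mathcal F_{>0}$.**

For $s\ge0$, the cokernel $M$ of a presentation then has a largest quotient $M_{>s}$ in $\mathcal F_{>s}$. It depends only on $M/\mathfrak m^pM$. It is the unique smallest quotient maximizing $\theta_s$, so no other quotient has the same dimension vector. The kernel of $M\to M_{>s}$ has no nonzero map to $\mathcal F_{>s}$. For $s>0$ we define $M_{\ge s}$ similarly, and there is an exact sequence
$$0\to M_{=s}\to M_{\ge s}\to M_{>s}\to0,\qquad M_{=s}\in\mathcal S_s.$$
Only finitely many $M_{=s}$ are nonzero. For small $\epsilon>0$ we have $M_{>s+\epsilon}=M_{>s}$ and $M_{>s-\epsilon}=M_{\ge s}$.

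Put $h_s(M)=\theta_s(M_{>s})$. For a general presentation of weight $m$, put
$$q_s(m)=\underline\dim M_{>s},\qquad h_s(m)=h_s(M),\qquad\phi_s(m)=m-\beta q_s(m).$$
Having a quotient of a given dimension vector is a closed condition. So $h_s(M)$ is upper semicontinuous, and $h_s(km)\le kh_s(m)$.

**Lemma 3.1.** *Let $s>0$. Suppose that over a dense open set of presentations of weight $m$ we have an algebraic family of quotients $E\in\mathcal S_s$ of $M_{=s}$. At a general point, its Kodaira–Spencer map satisfies*
$$\operatorname{rank}\kappa\ \ge\ \hom(M_{=s},E)-\phi_s(m)(E).$$

*Proof.* Work over $\Lambda/\mathfrak m^p$. This does not change $\operatorname{Ext}^1$ between objects of $\mathcal F_{>0}$. Put $A=M_{>s}$ and $K=\ker(M\to A)$. Pushing out along $K\to E$ gives quotients $M\to A'\to A$ with $\ker(A'\to A)=E$. On a dense open set, all these modules vary in flat families.

The map $\operatorname{Hom}(X_1,X_0)\to H^1(X,A')$ is onto. Up to sign, it sends a tangent vector to the pullback of its deformation class $\xi\in\operatorname{Ext}^1(A',A')$ to $\operatorname{Ext}^1(M,A')\subseteq H^1(X,A')$. If the vector lies in $\ker\kappa$, then $\xi$ restricts to zero on $E$, so it comes from $\operatorname{Ext}^1(A,A')$. Therefore
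$$\operatorname{rank}\kappa\ge\dim H^1(X,A')-\operatorname{rank}\bigl(\operatorname{Ext}^1(A,A')\to\operatorname{Ext}^1(M,A')\bigr).$$
By the long exact sequence for $0\to K\to M\to A\to0$, the right side equals
$$\hom(K,A')-m(A')+[A,A'].$$

Now $\operatorname{Hom}(A',A)=\operatorname{Hom}(M,A)$. Also $\operatorname{Ext}^1(A',A)$ embeds in $H^1(X,A)$, because $\ker(M\to A')$ has no nonzero map to $A$. Hence $[A',A]\ge m(A)$, and so $[A,A']\ge m(A)+\langle A,E\rangle$. Finally $\hom(K,A')\ge\hom(M_{=s},E)$. ∎

The next proof is modelled on Mukai's Chern class argument for the connectedness of moduli spaces.

**Proposition 3.2.** *The map $\phi_t:\mathbb Z^n\to\mathbb Z^n$ is injective for every $t\ge0$.*

*Proof.* Suppose $\phi_t(m)=\phi_t(m')=\mu$, and let $M,M'$ be the general cokernels. Let $s>t$ be the first value at which $w=\underline\dim M_{=s}$ or $w'=\underline\dim M'_{=s}$ is nonzero. We show that $w\le w'$. By symmetry $w=w'$, so $\phi_s(m)=\phi_s(m')$. After finitely many such steps we get $m=m'$.

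Assume $w\ne0$. Let $Z$ be the closure, in the semistable locus, of the union of the orbits of the general modules $M_{=s}$. It is irreducible. Lemma 3.1, (2.2) and $\langle w,w\rangle=0$ give
$$\dim Z-\dim GL_w\ge-\mu(w).$$

Fix $A=M_{\ge s}$ and $A'=M'_{\ge s}$, and put $b=\underline\dim(A\oplus A')$. Consider triples $(E,\varphi,\varphi')$ such that:

- $E\in Z$;
- $\varphi:E\to A$ and $\varphi':E\to A'$ are vertex-graded linear maps;
- $\ker\varphi\cap\ker\varphi'$ contains no nonzero submodule belonging to $\mathcal S_s$.

Let $F$ be the space of such triples modulo $GL_w$. It is closed in a framed moduli space of Engel and Reineke [ER], taken in dual form. The action is free, and that moduli space is projective over the variety of semisimple representations. Since $Z$ consists of nilpotent representations, $F$ is an irreducible projective variety, and
$$\dim F\ge b\cdot w-\mu(w).$$
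It carries tautological bundles $\mathcal E_i$.

Apply Lemma 2.1(a) to $M\to A$. We get a complex $Y$ of weight $\mu$, and hence a complex of bundles on $F$ with fibres
$$\bigoplus_i\operatorname{Hom}_{\mathbb C}(E_i,A_i)\xrightarrow{\ \partial\ }D\operatorname{Hom}(Y_1,E)\to D\operatorname{Hom}(Y_0,E).$$
Here $\ker\partial=\operatorname{Hom}_\Lambda(E,A)$. The second map is onto by (2.4), so its kernel is a vector bundle $\mathcal K$. The bundle
$$\mathcal V=\mathcal K\oplus\bigoplus_i\mathcal Hom(\mathcal E_i,A'_i)$$
has K-theory class $\sum(b_i-\mu_i)[\mathcal E_i^\vee]$. In particular its rank is $b\cdot w-\mu(w)\le\dim F$.

Consider its section $(\partial\varphi,\varphi')$. At a zero, $\varphi'=0$ and $\varphi$ is a homomorphism. Then $\varphi$ lands in $M_{=s}$. Its kernel lies in $\mathcal S_s$ and hence vanishes, so $\varphi$ is an isomorphism onto $M_{=s}$. Thus the section has exactly one zero. It follows that $\dim F=\operatorname{rank}\mathcal V$ and that $\int_Fc_{\rm top}(\mathcal V)>0$ [Fu, §§7.1, 14.1].

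Exchanging the roles of $A$ and $A'$ gives a bundle $\mathcal V'$ on the same $F$, with the same K-theory class. So its section $(\varphi,\partial'\varphi')$ also has a zero. At that zero, $\varphi'$ embeds $E$ in $M'_{=s}$. Hence $w\le w'$. ∎

**Proposition 3.3.** *Let $k\ge1$, $s>0$ and $m\in\mathbb Z^n$. There is $a\in\mathbb N^n$ such that $m'=m-\beta a$ satisfies*
$$q_s(km')=k\,(q_s(m)-a),\qquad h_0(km')\le k\,(h_0(m)-\theta(a)).$$

*Proof.* Put $q=q_s(m)$. Apply Lemma 2.1(a) to a general $M\to M_{>s}$, obtaining $Y$. We deform $Y^{\oplus k}$ and turn the result back into a presentation.

*A smooth family.* Over $\Lambda/\mathfrak m^{2p}$, consider all complexes $z=(u,v)$ with the same terms as $Y^{\oplus k}$. Impose the open conditions $A(z)\in\mathcal F_{>s}$ and $K(z)_{>s}=0$. The differential of $(u,v)\mapsto vu$ then has cokernel
$$\operatorname{coker}u^*\otimes_\Lambda\operatorname{coker}v=D\operatorname{Hom}(K(z),A(z))=0.$$
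So this open set is smooth. Let $\mathcal Y$ be its component through $Y^{\oplus k}$, and let $q'$ be the generic value of $\underline\dim A(z)$ on $\mathcal Y$. By semicontinuity $q'\le kq$.

*Divisibility.* The group $GL_k$ acts on $\mathcal Y$ by conjugation and fixes $Y^{\oplus k}$. The number $q'_i$ is the rank of the equivariant coherent sheaf $(\operatorname{coker}u^*)_i$, on which scalars act with weight $\pm1$. This rank is the alternating sum of the dimensions of its Tor groups at the fixed point. Each of these is a representation of $GL_k$ of central weight $\pm1$. Its determinant is a power of $\det$, so its dimension is divisible by $k$. Thus $q'=k(q-a)$ with $a\in\mathbb N^n$. Put $m'=m-\beta a$. The complexes $z$ have weight $km'-\beta q'$.

*Variation of $A(z)$.* Let $z$ be general and put $B=DA(z)$. View $z^*$ as a complex in degrees $2,1,0$, so that $H_0(z^*)=B$. Then $H^0(z^*,B)=\operatorname{End}B$ and $H^2(z^*,B)=0$. Hence
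$$\dim H^1(z^*,B)=\hom(B,B)-km'(q').$$
Any cocycle lifts to a map $\dot u^*$. The cocycle condition and projectivity give $\dot v^*$ with $\dot u^*v^*+u^*\dot v^*=0$. So the composite
$$T_z\mathcal Y\to\operatorname{Ext}^1(B,B)\to H^1(z^*,B)$$
is onto. By (2.2), the closure $Z$ of the union of the orbits of the general $A(z)$ satisfies
$$\dim Z\ge\dim GL_{q'}-km'(q').\tag{3.1}$$

*Lifting.* Lift $u,v$ to $\Lambda$. By Nakayama's lemma, $\operatorname{coker}u^*$ is still annihilated by $\mathfrak m^p$. The composite $u^*v^*$ has entries in $\mathfrak m^{2p}$, so it equals $u^*v_1^*$ for some $v_1$ with entries in $\mathfrak m^p$. Replacing $v$ by $v-v_1$ gives a complex over $\Lambda$ with the same $A(z)$ and the same $K(z)/\mathfrak m^pK(z)$.

Lemma 2.1(b) now gives a presentation $X'$ of weight $km'$ whose cokernel $M'$ has $M'_{>s}=A(z)$. By semicontinuity,
$$h_0(km')\le h_0(M')=\theta(q')+h_0(K(z))\le\theta(q')+k\,h_0(K(Y)).$$
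Since $h_0(K(Y))=h_0(m)-\theta(q)$, this is the required inequality.

*Genericity.* Work over $\Lambda/\mathfrak m^p$ and put $V=\operatorname{Hom}(X'_1,X'_0)$. The triples
$$(E\in Z,\quad\pi:X'_0\twoheadrightarrow E,\quad f:X'_1\to\ker\pi)$$
form an irreducible variety of dimension $\dim Z+\dim V+km'(q')$. By (3.1), this is at least $\dim V+\dim GL_{q'}$. The fibre over $X'\in V$ is a single $GL_{q'}$-orbit, so the projection to $V$ is dominant. The condition $E=(\operatorname{coker}f)_{>s}$ defines a nonempty open set of triples. Hence $q_s(km')=q'$. ∎

**Lemma 3.4.** *Let $s>0$, and suppose that the dimension vectors in $\mathcal S_s$ lie in $\ker\beta$. Suppose there is a module $N$ with $\operatorname{Hom}(S,N)\ne0$ and $\operatorname{Ext}^1(S,N)=0$ for all simple objects $S$ of $\mathcal S_s$. For a general presentation of weight $m$, the object $M_{=s}$ is then projective in $\mathcal S_s$, and*
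$$\hom(M_{=s},S)=\max(m(S),0)\quad\text{for all such }S.$$

A projective object of finite length is determined by its top, so this determines $M_{=s}$ up to isomorphism.

*Proof.* Let $N'=\ker(N\to N_{\ge s})$. Since $\operatorname{Ext}^1(S,N)=0$, $\langle S,N'\rangle=0$ and $\operatorname{Hom}(N',S)=0$,
$$\hom(S,N_{\ge s})=\hom(S,N)-[S,N']=\hom(S,N)-[N',S]>0.$$
So every simple object of $\mathcal S_s$ embeds in $N_{=s}$, and there are finitely many of them.

If $\operatorname{Hom}(M_{=s},S)\ne0$ generically, we get a family of quotients isomorphic to $S$. Its Kodaira–Spencer map is zero. Since $\phi_s(m)(S)=m(S)$, Lemma 3.1 gives $\hom(M_{=s},S)\le m(S)$.

The numbers $m(S)$ all have the same sign. If they are $\le0$, it follows that $M_{=s}=0$. Suppose they are positive, and apply Lemma 2.1(a) to $M\to M_{>s}$. On $\mathcal S_s$ we have $H^0(Y,-)=\operatorname{Hom}(M_{=s},-)$ and $H^2(Y,-)=0$. Thus
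$$\hom(M_{=s},S)=m(S)+\dim H^1(Y,S),$$
which forces $H^1(Y,S)=0$. So $H^1(Y,-)$ vanishes on $\mathcal S_s$, and $\operatorname{Hom}(M_{=s},-)$ is exact there. ∎

## 4. Proof of the saturation theorem

Let $N$ be $\tau^-$-rigid, and put $\theta_i=[S_i,N]$. By [CLS, Proposition 3.5],
$$\hom(E,N)-\theta(E)=\hom(\tau^-N,E),$$
computed over a sufficiently large truncation. By [AS, Proposition 5.8], the right side vanishes for $E\in\operatorname{Sub}N$. Also $\operatorname{Sub}N$ is closed under extensions. It follows that $\mathcal F_{>0}=\operatorname{Sub}N$. So Section 3 applies to $\theta$, and
$$h_0(m)=\hom(m,N).$$

Let $L$ be a subgroup with $\operatorname{im}\beta\subseteq L\subseteq\mathbb Z^n$. We prove that $N$ has no holes in $L$, by induction on the rank of $L$, simultaneously for all Jacobian algebras and all $\tau^-$-rigid $N$. Rank zero is trivial.

### 4.1. A finite set of holes is empty

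**Proposition 4.1.** *Suppose $N$ has finitely many holes in $L$. Then $q_s(km)=kq_s(m)$ for all $m\in L$, $k\ge1$ and $s\ge0$. In particular, by (2.1), $N$ has no holes in $L$.*

*Proof.* Fix $k$. The function $\Delta(m)=h_0(m)-h_0(km)/k$ is nonnegative and supported on holes. Put $T=\sum_{m\in L}\Delta(m)<\infty$.

For $s>0$ and $m\in L$, choose $a(m)$ as in Proposition 3.3, and put $\psi(m)=m-\beta a(m)\in L$. We have $\phi_s(k\psi(m))=k\phi_s(m)$, so $\psi$ is injective by Proposition 3.2. It fixes every point outside
$$H_s=\{m\in L:a(m)\ne0\},$$
and therefore maps $H_s$ into itself.

The function $\lambda(m)=(h_0(km)-h_s(km))/k$ is nonnegative. Proposition 3.3 gives
$$\lambda(\psi m)\le h_0(m)-h_s(m)-s\rho(a(m))\le\lambda(m)+\Delta(m)-s\rho(a(m)).\tag{4.1}$$
Along an infinite orbit in $H_s$, this would make $\lambda$ negative. So all orbits are cycles. Summing (4.1) around a cycle gives
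$$0<s\sum\rho(a(m))\le\sum\Delta(m)\le T.$$
Each cycle therefore contains a hole and has diameter $O(T/s)$.

Consequently, for any $s_0>0$, one finite set $P\subset L$ contains $H_s$ for all $s\ge s_0$. Put $\delta_s(m)=q_s(m)-q_s(km)/k$. This vanishes outside $H_s$. Since $\psi$ permutes $H_s$,
$$\sum_{m\in P}\delta_s(m)=\sum_{m\in H_s}a(m)\in\ker\beta\qquad(s\ge s_0).\tag{4.2}$$

Suppose $\delta_t$ is nonzero on $P$ for some $t\ge s_0$, and let $s$ be the supremum of such $t$. The functions $t\mapsto\delta_t(m)$ are right-continuous step functions vanishing for large $t$. So $s>s_0$, and $\delta_s=0$ on $P$.

Let $\gamma$ be a nonzero dimension vector in $\mathcal S_s$, and take $t$ slightly below $s$. Every $\delta_t(m)$ with $m\in P$ is a multiple of $\gamma$. The multiple is nonnegative, because $\theta_t(\gamma)>0$ and
$$\theta_t(\delta_t(m))=h_t(m)-h_t(km)/k\ge0.$$
These multiples are not all zero, so (4.2) gives $\beta\gamma=0$.

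Since $\mathcal S_s\subseteq\operatorname{Sub}N$, Lemma 3.4 applies. It shows that $M_{=s}$ in weight $km$ is the direct sum of $k$ copies of $M_{=s}$ in weight $m$. Hence $\delta_t=0$ on $P$, a contradiction.

So $\delta_s=0$ on $L$ for all $s>0$, and by right-continuity also for $s=0$. ∎

### 4.2. There are finitely many holes

**Lemma 4.2.** *Assume the induction hypothesis. For $m,\eta\in L$ with $\eta\ne0$, some $m+t\eta$ with $t\in\mathbb N$ is not a hole of $N$.*

*Proof.* Let $N_1\subseteq N_2$ be the smallest and largest submodules of $N$ maximizing $\eta$, and put $G=N_2/N_1$.

*Step 1: the outer factors.* The weights $\mu$ with $\hom(\mu,N_1)=\mu(N_1)$ form a monoid containing every $\varepsilon_i$. For large $r$, the weight $r\eta-\varepsilon_i$ is positive on all nonzero quotients of $N_1$. By (2.1), the monoid contains $k(r\eta-\varepsilon_i)$ for some $k\ge1$ and all $i$. It therefore contains $kr\eta$ and all $kr\eta-\varepsilon_i$, and hence $m+t\eta$ for all large $t$.

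The weights with $\hom(\mu,N/N_2)=0$ form a monoid containing every $-\varepsilon_i$, and the same argument applies. Thus for all large $t$,
$$\hom(m+t\eta,N_1)=(m+t\eta)(N_1),\qquad\hom(m+t\eta,N/N_2)=0.\tag{4.3}$$
If $G=0$ we are done, so assume $G\neq0$.

*Step 2: the middle factor is rigid.* The module $G$ is $\eta$-semistable. By Lemma 2.2, the extension closure $\mathcal W$ of its stable factors $T_a$ is the module category of a Jacobian algebra $\Lambda'$. We claim that $G$ is $\tau^-$-rigid in $\mathcal W$.

Let $E\subseteq G^r$ be a subobject in $\mathcal W$, with preimage $\tilde E\subseteq N_2^r$. Comparing signs of $\eta$ gives
$$\operatorname{Hom}(N_1,G)=\operatorname{Hom}(\tilde E,N/N_2)=\operatorname{Hom}(N_1,N^r/\tilde E)=0.$$
So there are injections
$$\operatorname{Ext}^1(E,G)\hookrightarrow\operatorname{Ext}^1(\tilde E,G),$$
$$\operatorname{Ext}^1(\tilde E,N_2)\hookrightarrow\operatorname{Ext}^1(\tilde E,N)=0,\qquad\operatorname{Ext}^1(N_1,\tilde E)\hookrightarrow\operatorname{Ext}^1(N_1,N^r)=0.$$
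By (2.3), the sequence
$$\operatorname{Ext}^1(\tilde E,N_2)\to\operatorname{Ext}^1(\tilde E,G)\to D\operatorname{Ext}^1(N_1,\tilde E)$$
is exact. This proves the claim.

Let $L'$ be the image of $L$ under $\mu\mapsto\mu'=(\mu(T_a))_a$. It has smaller rank, since $\eta'=0$. It contains the image of the map $\beta$ for $\Lambda'$, since the skew form of $\Lambda'$ is the restriction of that of $\Lambda$. By induction,
$$\hom_{\Lambda'}(m',G)=m(U)\quad\text{for some }U\subseteq G\text{ with }\eta(U)=0.\tag{4.4}$$

*Step 3: return to $\Lambda$.* We use the linearization device of universal localization, due to Cohn and Schofield. For a map $b$ of projectives write $b_G=\operatorname{Hom}(b,G)$. Let $\Sigma$ be the set of presentations $\sigma$ with weight in $\mathbb N\eta$ and $\sigma_G$ invertible. By (2.1), it has a member of nonzero weight.

Call the maps $c_G\sigma_G^{-1}b_G$ with $\sigma\in\Sigma$ *rational*. Block triangular matrices show that sums and composites of rational maps are rational. So the rational endomorphisms of $G=\operatorname{Hom}(\Lambda,G)$ form an algebra $\Gamma$ containing the image of $\Lambda$.

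For a submodule $E\subseteq G^r$ and $\sigma\in\Sigma$, the map $\sigma_E$ is injective. It is bijective for all $\sigma\in\Sigma$ exactly when $\eta(E)=0$. Hence the $\Gamma$-submodules of $G^r$ are its subobjects in $\mathcal W$. Since $G$ is faithful over $\Gamma$, the category $\operatorname{mod}\Gamma$ is the full subcategory of $\mathcal W$ formed by subquotients of powers of $G$. This is $\operatorname{mod}(\Lambda'/\operatorname{ann}G)$.

Choose $X_1,X_0$ giving weight $m$. A general map $\Gamma\otimes_\Lambda X_1\to\Gamma\otimes_\Lambda X_0$ has weight $m'$. On $G$ it induces a rational map $c_G\sigma_G^{-1}b_G$, whose kernel has dimension $m(U)$ by (4.4). That kernel is isomorphic to the kernel of
$$\begin{pmatrix}\sigma_G&b_G\\c_G&0\end{pmatrix}.$$
This matrix comes from a presentation over $\Lambda$ of weight $m+t\eta$. By adding members of $\Sigma$ as direct summands, we obtain $\hom(m+t\eta,G)\le m(U)$ for arbitrarily large $t$. Together with (4.3), this gives
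$$\hom(m+t\eta,N)\le(m+t\eta)(N_1)+(m+t\eta)(U)\le f_N(m+t\eta).\qquad∎$$

*Proof of Theorem B.* Cover $L\otimes\mathbb R$ by finitely many rational simplicial cones on which $f_N$ is linear. By (2.1), choose generators $\eta_j\in L$ of each cone that are not holes. Within one cone, a sum of non-holes is a non-hole.

Every point of $L$ in the cone is $m+\sum t_j\eta_j$, with $t_j\in\mathbb N$ and $m$ in a fixed finite subset of the cone. By Lemma 4.2, it is not a hole once some $t_j$ is large. So $L$ contains finitely many holes, and Proposition 4.1 completes the induction. ∎

**From now until the end of Section 6, $\dim\Lambda<\infty$.** Theorem B for the indecomposable injectives $I_i$ gives
$$d(m)_i=\max_{U\subseteq I_i}m(U).\tag{4.5}$$

*Proof of Corollary C.* Apply Proposition 4.1 to $N=D\Lambda$, for which $\theta=(1,\dots,1)$. As $s$ and $\rho$ vary, the positive multiples of the weights $\theta-s\rho$ are dense in $\mathbb R^n$. So the two polytopes in part 1 have the same support function.

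Let $H(k,l)$ be the minimum of $\hom(M,N)$ over cokernels $M$ of weight $km$ and kernels $N$ of weight $l\theta$. By §2.1 and part 1 for $\Lambda^{\rm op}$,
$$\inf_kH(k,l)/k=f_{N_{l\theta}}(m)=l\,f_{N_\theta}(m).$$
So the right side of part 2 equals $\inf_{k,l}H(k,l)/(kl)$. Dually, so does the left side. ∎

## 5. The generic functions span

We use Hall algebra conjugation as in Nagao [N] and Bridgeland [B]. Reading a coefficient in the chart indexed by its own exponent is the way theta coefficients are extracted in [GHKK].

We need two theorems of Joyce on the motivic Hall algebra of nilpotent modules over a Jacobian algebra; see also [Mo, §3]. We write products with the submodule on the left, and complete by dimension vector. Let $\mathfrak g$ be the Lie subalgebra of stack functions with algebra stabilizers supported on virtual indecomposables.

- **Absence of poles** [J2, Theorem 8.7]. The logarithm of the characteristic function of the semistable modules of a given slope lies in $\mathfrak g$.
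- **Integration** [J1, §6.6]. Since $\langle-,-\rangle$ is bilinear, there is a graded Lie algebra map $\Psi$ from $\mathfrak g$ to the completed Lie algebra with basis $z^d$ and bracket $[z^d,z^e]=\pm\langle d,e\rangle z^{d+e}$. The overall sign is a convention. For a stack of bricks of dimension vector $d$ with coarse moduli space $V$, it sends the characteristic function to $\chi(V)z^d$. Its definition depends only on the underlying stack function.

For $\mu\in\mathbb Z^n$, let $\mathcal T$ be the torsion class of $\Lambda$-modules all of whose nonzero quotients have $\mu>0$. Let $\mathcal F$ be its torsion-free class. By Harder–Narasimhan filtrations, $1_{\mathcal T}$ is an ordered product of characteristic functions of semistables. So $\log1_{\mathcal T}\in\mathfrak g$, and we write $\Psi(\log1_{\mathcal T})=\sum_{d\ne0}J_dz^d$.

Define operators on $\mathbb Q[x^{\pm1}][[y]]$ by
$$\partial_d(x^{-\nu}y^e)=\pm\nu(d)\,x^{\beta d-\nu}y^{e+d},\qquad\Phi_\mu=\exp\Bigl(-\sum_dJ_d\partial_d\Bigr),$$
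with the same sign as in the bracket. The operator $\Phi_\mu$ commutes with multiplication by the $y_i$, and $\Phi_\mu-\mathrm{id}$ strictly raises $y$-degrees.

**Lemma 5.1.** *Let $X$ have weight $m$ and cokernel $M$, and put $\mu=m-\beta e$. If the coefficient of $y^e$ in $\Phi_\mu C(X)$ is nonzero, then $e+d(\mu)\le\underline\dim M$.*

*Proof.* Add a vertex $\infty$ to $Q$. Add an arrow $a_j:\infty\to i$ for each summand $P_i$ of $X_0$, and an arrow $b_k:i\to\infty$ for each summand $P_i$ of $X_1$. Represent $X$ by a matrix $(f_{kj})$ of linear combinations of paths. Let $\tilde\Lambda$ be the Jacobian algebra of
$$W+\sum b_kf_{kj}a_j.$$
The $\tilde\Lambda$-modules vanishing at $\infty$ are the $\Lambda$-modules. For such a module $E$,
$$\operatorname{Ext}^1(S_\infty,E)=\operatorname{Hom}(M,E),\qquad\langle S_\infty,E\rangle=-m(E).$$

Call a $\tilde\Lambda$-module *framed* if it has dimension one at $\infty$. Let $Z_{\mathcal T}$ be the characteristic function of the framed modules $\tilde E$ with
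$$\operatorname{Hom}(\mathcal T,\tilde E)=0=\operatorname{Hom}(\tilde E,\mathcal F).$$
Every framed module has a unique filtration whose factors are, in order, an object of $\mathcal T$, such an $\tilde E$, and an object of $\mathcal F$.

The same holds for the torsion class $0$. So $Z_0*1_{\operatorname{mod}\Lambda}=1_{\mathcal T}*Z_{\mathcal T}*1_{\mathcal F}$. Since $1_{\operatorname{mod}\Lambda}=1_{\mathcal T}*1_{\mathcal F}$, we obtain
$$Z_{\mathcal T}=1_{\mathcal T}^{-1}*Z_0*1_{\mathcal T}.\tag{5.1}$$

The modules counted by $Z_0$ are those generated at $\infty$. They are bricks, and nilpotency forces all $b_k$ to act as zero on them. Their moduli spaces are therefore the varieties $\operatorname{Quot}_{e'}M$.

Identify $z^{(e',1)}$ with $x^{\beta e'-m}y^{e'}$. Then $\Psi(Z_0)=C(X)$, and $\operatorname{ad}z^{(d,0)}$ becomes $\partial_d$. So (5.1) gives $\Psi(Z_{\mathcal T})=\Phi_\mu C(X)$. By hypothesis, $Z_{\mathcal T}$ therefore counts some module $\tilde E$ of dimension vector $(e,1)$.

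Let $U\in\mathcal T$ be the torsion submodule of the injective $\Lambda$-module $I_i$. It maximizes $\mu$, so $d(\mu)_i=\mu(U)$ by (4.5). Since $\operatorname{Hom}(U,\tilde E)=0$ and $\operatorname{Hom}(\tilde E,I_i/U)=0$,
$$d(\mu)_i=\langle U,\tilde E\rangle\le-[\tilde E,U]\le-[\tilde E,I_i].$$
The function $-[-,I_i]$ is subadditive on short exact sequences. Its value on $S_j$ is $-\delta_{ij}$, and its value on $S_\infty$ is $\dim M_i$. Hence $d(\mu)_i\le\dim M_i-e_i$. ∎

*Proof of Theorem A(1).* The term of lowest $y$-degree in $y^eC_\nu$ is $x^{-\nu}y^e$. So the $C_\nu$ are linearly independent over $\mathbb Z[y^{\pm1}]$, and there is a unique formal expansion
$$C(X)=\sum_{e\in\mathbb N^n}c_e\,y^eC_{m-\beta e},\qquad c_e\in\mathbb Z.$$

Let $\Omega$ be the finite set of $e\in\mathbb N^n$ with $e+d(m-\beta e)\le\underline\dim M$. Suppose $c_e\ne0$ for some $e\notin\Omega$, and take such an $e$ minimal. Put $\mu=m-\beta e$ and
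$$u=C(X)-\sum_{e'\in\Omega}c_{e'}y^{e'}C_{m-\beta e'}.$$
By minimality, the coefficient of $y^e$ in $\Phi_\mu u$ is $c_ex^{-\mu}\ne0$. So one of the finitely many terms defining $u$ contributes to this coefficient.

If that term is $C(X)$, Lemma 5.1 gives $e\in\Omega$. If it is the term indexed by $e'\in\Omega$, Lemma 5.1 gives
$$e+d(\mu)\le e'+d(m-\beta e')\le\underline\dim M,$$
so again $e\in\Omega$. This is a contradiction. ∎

## 6. Specializing the coefficients

We prove Theorem A(2). The use of leading terms parallels valuative independence for theta functions [CMMM].

Let $\mathbb K$ be the field, and put $\mathcal B=\mathcal A\otimes_{\mathbb Z[y^{\pm1}]}\mathbb K$. It has basis $(C_m)$ and is graded by $\mathbb Z^n/\operatorname{im}\beta$. The evaluation map $\pi:\mathcal B\to\mathbb K[x^{\pm1}]$ sends different degrees to polynomials with disjoint supports. Its image is the span of all specialized functions. We show that **on each graded piece, $\pi$ is injective or zero**.

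*Leading terms.* Order the monomials in $x$ by an injective additive map $v:\mathbb Z^n\to\mathbb R$, and put $\theta=v\circ\beta$. Then $\theta(e)=0$ for an integer vector $e$ exactly when $\beta e=0$.

The leading term of $C_m$ comes from the quotients of $M$ maximizing $\theta$. These lie between $M_{\ge0}$ and $M_{>0}$. So the leading term is
$$x^{-\phi_0(m)}\,y^{q_0(m)}F_m(y).$$
Here $F_m$ is a polynomial whose exponents lie between $0$ and $w(m)=\underline\dim M_{=0}$, and both extreme coefficients are $1$. By Proposition 3.2, the leading $x$-exponents are pairwise distinct.

We claim that $w(m)$ depends only on the degree of $C_m$, and vanishes in degree zero. Given two weights, apply Section 3 to $\theta+\epsilon(1,\dots,1)$, with $\rho$ close to $(1,\dots,1)$ and $\epsilon>0$ small. For each of the two general modules, the original $M_{=0}$ is filtered by the new factors $M_{=s}$ with $0<s\le2\epsilon$. These factors have $\theta=0$, so their dimension vectors lie in $\ker\beta$. By Lemma 3.4 with $N=D\Lambda$, they depend only on $m|_{\ker\beta}$, and they vanish when this restriction is zero. This proves the claim.

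In degree zero we thus have $F_m=1$. So $\pi$ is injective on $\mathcal B_0$.

*No torsion.* Let $C_l$ have degree zero. The highest basis element $C_{m'}$ in the expansion of $C_lC_m$ satisfies $\phi_0(m')=\phi_0(l)+\phi_0(m)$. If $c(y)$ is its coefficient, then $cF_{m'}$ is a monomial times $F_m$. Since $w(m')=w(m)$, comparing degrees in each $y_i$ shows that $c$ is a monomial with coefficient $1$. So $c$ stays nonzero in $\mathbb K$. Comparing highest basis elements, we get $ab\ne0$ for all nonzero $a\in\mathcal B_0$ and $b\in\mathcal B$.

*Rank one.* Extend $d$ to $\mathbb R^n$ by (4.5), and put
$$\|m\|=\max\{|m-\beta e|:\ 0\le e\le d(m)\}.$$
This function is Lipschitz, positively homogeneous and at least $|m|$. So the number of points with $\|m\|\le t$ in any coset of $\operatorname{im}\beta$ is asymptotic to $c\,t^{\operatorname{rank}\beta}$, with $c>0$ independent of the coset.

By Theorem A(1), if $C_{m'}$ occurs in $C_lC_m$ then $\|m'\|\le\|l\|+\|m\|$. Write $\mathcal B^{\le t}$ for the resulting filtration.

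Let $b,b'$ be nonzero elements of the same degree $\kappa$. For some constant $t_0$, the spaces $\mathcal B_0^{\le t}b$ and $\mathcal B_0^{\le t}b'$ lie in $\mathcal B_\kappa^{\le t+t_0}$. All three spaces have asymptotically the same dimension. Hence $ab=a'b'$ for some nonzero $a,a'\in\mathcal B_0$. If $\pi(b)=0$, then $\pi(a')\pi(b')=0$, and so $\pi(b')=0$. This proves the assertion.

Finally, every degree contains a monomial in the functions $C_{-\varepsilon_i}=x_i$ and $C_{\varepsilon_i}$. If no $C_{\varepsilon_i}$ specializes to zero, $\pi$ is therefore injective in every degree. ∎

## 7. The counterexample

Let $Q$ have vertices $\mathbb Z/3\cup\{\infty\}$, arrows $a_i,b_i,c_i:i\to i+1$ for $i\in\mathbb Z/3$, and one arrow $\infty\to0$. Its exchange matrix has determinant $9$. Put $a=\sum a_i$, $b=\sum b_i$, $c=\sum c_i$ and
$$W=abc-acb+\tfrac16c^6+\tfrac19a^9.$$
The relations are
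$$ab-ba=-c^5,\qquad bc-cb=-a^8,\qquad ca=ac.$$
So the associated graded module of $P_0$ is a quotient of $\mathbb C[a,b,c]$, and $P_0/\mathfrak m^5P_0=\mathbb C[a,b,c]/(a,b,c)^5$.

Consider presentations $P_1^2\to P_0$, of weight $m=\varepsilon_0-2\varepsilon_1$, whose two entries have independent linear parts. Their cokernels are uniserial of length at least $5$.

- The presentation $(a,b)$ has cokernel $\mathbb C[c]/(c^5)$. So the general cokernel has length $5$.
- The presentation $X=(b,c)$ has cokernel $\mathbb C[a]/(a^8)$.

Put $y=1$. We have $x^{\beta(\varepsilon_0+\varepsilon_1+\varepsilon_2)}=x_\infty$. Listing the quotients of the two uniserial modules gives, for one Laurent polynomial $u\ne0$,
$$C_m=(1+x_\infty)\,u,\qquad C(X)=(1+x_\infty+x_\infty^2)\,u.$$

Since $\operatorname{Hom}(P_\infty,P_0)=0$, we have $x_\infty^jC_m=C_{m-j\varepsilon_\infty}$ for $j\ge0$. These are generic functions in the sense of [CLS], by Plamondon's theorem for a large truncation and [CLS, Lemma 5.6]. Thus, formally,
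$$C(X)=C_m+\sum_{j\ge2}(-1)^jC_{m-j\varepsilon_\infty}.$$

Every generic function is $x^g$ plus terms $x^{g+\beta e}$ with $0\ne e\in\mathbb N^4$, and distinct components have distinct $g$ [CLS, Theorem 1.2]. Since $\beta$ is injective, formal expansions in generic functions are unique. So $C(X)$ is not a finite linear combination of generic functions. This proves Theorem D. ∎

I have not determined whether this potential is non-degenerate.
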